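# A short proof of Ax's conjecture in all characteristics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kollár proved that every pseudo algebraically closed field of characteristic 0 is $C_1$, using resolution of singularities and Kawamata–Viehweg vanishing. We give an elementary proof, based on two dimension counts for the solutions of homogeneous equations modulo $t^m$. The proof works in every characteristic. It shows that every perfect pseudo algebraically closed field is $C_1$.

## 1. Introduction

A field $k$ is $C_1$ if every form in $k[x_0,\dots,x_n]$ of degree $d$, with $1\le d\le n$, has a nontrivial zero in $k^{n+1}$. It is *pseudo algebraically closed* (PAC) if every geometrically integral $k$-variety has a $k$-point. Varieties are nonempty by convention. Ax [Ax, Problem 3] asked whether every perfect PAC field is $C_1$. We prove the following.

**Theorem.** *Let $k$ be any field. Let $f_1,\dots,f_s\in k[x_0,\dots,x_n]$ be forms of positive degrees $d_1,\dots,d_s$ with $d_1+\dots+d_s\le n$. Then the scheme*
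$$X=(f_1=\dots=f_s=0)\subset\mathbb P^n_k$$
*contains a geometrically irreducible closed $k$-subvariety $Y$. If $k$ is perfect, then $Y$ is geometrically integral.*

If $k$ is perfect and PAC, then $Y$ has a $k$-point, and hence so does $X$. The case $s=1$ gives:

**Corollary.** *Every perfect PAC field is $C_1$. In particular, every PAC field of characteristic $0$ is $C_1$.*

### Previous results

Ax [Ax, Theorem D] treated fields with abelian absolute Galois group. The approach through geometrically irreducible subvarieties is due to Denef, Jarden and Lewis [DJL].

In characteristic 0, the Corollary and the Theorem are Theorems 1 and 2 of Kollár [Ko]. He realizes a subscheme of $X$ as a degeneration of Fano varieties and resolves the singularities of the family. He then proves a variant of the Kollár–Shokurov connectedness theorem using Kawamata–Viehweg vanishing. Hogadi and Xu [HX] extended his result to degenerations of rationally connected varieties, using the minimal model program.

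Perfect PAC fields were also known to be $C_1$ when they contain an algebraically closed field, and to be $C_2$ when they have positive characteristic [FJ, Theorem 21.3.6]. Starr [St1, St2] reproved and extended these results using rational connectedness and rational simple connectedness. See [Wi] for a survey.

### What is new

1. **The proof is elementary.** Beyond the basic theory of algebraic sets, it uses only the three textbook facts recalled in §2. It needs no resolution of singularities, cohomology, canonical divisors or theorems on rational curves.
2. **There is no hypothesis on the characteristic.** To my knowledge, the Theorem and the Corollary were open in positive characteristic.

Kollár's route passes through a more general statement about degenerations of arbitrary Fano varieties [Ko, Theorem 3]. We bypass that statement and do not reprove it.

### The idea and its sources

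Over $\bar k$, we measure how fast the dimension of the space of solutions modulo $t^m$ grows with $m$. Call an ideal *good* if requiring it to vanish to order proportional to $m$ does not lower this rate. A maximal good ideal is prime for formal reasons. One dimension count shows that it is not the irrelevant ideal, and a second shows that it is Galois invariant. Its zero set is $Y$.

This construction is modelled on Kawamata's minimal log canonical centres [Ka] and on Mustață's description of log canonical thresholds by jet schemes [Mu]; see [Zh] for positive characteristic. The rescaling in Lemma 1 is of the kind used for jets of cones in [dFEM, §3]. The family in Lemma 2, in which two points collide, is a finite version of the factorization structure on arc spaces [BD, KV]. No result from these works is used below.

## 2. Three standard facts

Let $K$ be an algebraic closure of $k$, and let $G=\operatorname{Aut}(K/k)$. The fixed field $k'$ of $G$ is the perfect closure of $k$.

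A *cone* is a subset of a finite-dimensional $K$-vector space defined by the vanishing of forms of positive degree. Every cone contains $0$. Its dimension is the largest dimension of an irreducible component.

**(A)** *Imposing $r$ homogeneous equations of positive degree lowers the dimension of a cone by at most $r$.*

This is the dimension theorem [Ha, I.7.1–7.2].

**(B)** *For $a\in K$, let $W_a$ be the cone defined by a fixed set of polynomials $F(a,u)$, each homogeneous of positive degree in $u$. Then $\dim W_a\le\dim W_0$ for all but finitely many $a$.*

This is semicontinuity of fibre dimension. To recall the proof, let $r=\dim W_0$, and choose a linear subspace $L$ of codimension $r$ with $W_0\cap L=\{0\}$. By elimination theory [Ha, I.5.7A], the set of $a$ with $W_a\cap L\neq\{0\}$ is Zariski closed in $K$. It omits $0$, so it is finite. For $a$ outside it, (A) gives $\dim W_a\le r$.

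**(C)** *A $G$-stable linear subspace of $K^r$ has a basis with coordinates in $k'$.*

Indeed, its reduced row echelon basis is unique, and is therefore fixed by $G$.

## 3. Two dimension counts

Put $S=K[x_0,\dots,x_n]$ and $\mathfrak m=(x_0,\dots,x_n)$. From now on, an *ideal* of $S$ means a homogeneous ideal contained in $\mathfrak m$. For $q\in K[t]$, let $\operatorname{ord}q$ be its order of vanishing at $t=0$, with $\operatorname{ord}0=\infty$.

For an integer $m\ge1$, let $V_m$ be the space of tuples $u=(u_0,\dots,u_n)$ of polynomials in $K[t]$ of degree less than $m$. It has dimension $(n+1)m$. For an ideal $I$ and a real number $e$ with $0<e\le m$, define
$$
\begin{aligned}
J_m&=\{u\in V_m:\ \operatorname{ord}f_i(u)\ge m\ \text{ for all } i\},\\
J_m(I,e)&=\{u\in J_m:\ \operatorname{ord}g(u)\ge e\ \text{ for all forms } g\in I\}.
\end{aligned}
$$
Each coefficient of $g(u)$ is a form of degree $\deg g$ in the coefficients of $u$, so these sets are cones. The condition on $I$ can be tested on homogeneous generators. Since $J_m(I,e)=J_m(I,\lceil e\rceil)$, we may assume in both proofs below that $e$ is an integer.

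The first lemma is the only place where the hypothesis $\sum d_i\le n$ is used.

**Lemma 1.** $\ \dim J_m(\mathfrak m,e)\le\dim J_m-e$.

*Proof.* Identify $V_m$ with $(K[t]/t^m)^{n+1}$, so that $J_m(\mathfrak m,e)=J_m\cap t^eV_m$. Multiplication by $t^e$ is a linear surjection $V_m\to t^eV_m$ whose kernel has dimension $(n+1)e$. Hence the preimage $U$ of $J_m(\mathfrak m,e)$ satisfies
$$\dim U=\dim J_m(\mathfrak m,e)+(n+1)e .$$
Since $f_i$ is homogeneous of degree $d_i$,
$$U=\{u\in V_m:\ t^{ed_i}f_i(u)\equiv0 \pmod{t^m}\ \text{ for all } i\}.$$
So $J_m$ is cut out of the cone $U$ by the vanishing of the coefficients of $t^j$ in $f_i(u)$ for $\max(0,m-ed_i)\le j<m$. There are at most $e\sum d_i\le en$ such equations. By (A),
$$\dim J_m\ge\dim U-en=\dim J_m(\mathfrak m,e)+e.\qquad\square$$

**Lemma 2.** *For any two ideals $I$ and $I'$,*
$$\dim J_{2m}(I+I',e)\ \ge\ \dim J_m(I,e)+\dim J_m(I',e).$$

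*Proof.* For $a\in K$, let $W_a$ be the set of $u\in V_{2m}$ such that

- $t^m(t-a)^m$ divides $f_i(u)$ for all $i$;
- $t^e$ divides $g(u)$ for all forms $g\in I$;
- $(t-a)^e$ divides $g(u)$ for all forms $g\in I'$.

Each condition says that the remainder on division by a polynomial monic in $t$ is zero. The coefficients of this remainder are polynomials in $a$ and the coefficients of $u$, homogeneous of positive degree in the latter. So (B) applies to the family $W_a$.

For $a=0$, the definition gives
$$W_0=J_{2m}(I+I',e).$$

For $a\ne0$, the Chinese remainder theorem gives a linear isomorphism
$$V_{2m}\longrightarrow V_m\times V_m,\qquad u\longmapsto\bigl(u(t)\bmod t^m,\ \ u(t+a)\bmod t^m\bigr).$$
Because $t^m$ and $(t-a)^m$ are coprime and $e\le m$, this isomorphism maps $W_a$ onto $J_m(I,e)\times J_m(I',e)$. The field $K$ is infinite, so (B) gives $\dim W_0\ge\dim W_a$ for some $a\ne0$. This is the claimed inequality. $\square$

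## 4. Proof of the Theorem

For an ideal $I$ and $0<\varepsilon\le1$, set
$$
\lambda=\sup_{m\ge1}\frac{\dim J_m}{m},
\qquad
\lambda(I,\varepsilon)=\sup_{m\ge1}\frac{\dim J_m(I,\varepsilon m)}{m}.
$$
Then $0\le\lambda(I,\varepsilon)\le\lambda\le n+1$. Call $I$ *good* if $\lambda(I,\varepsilon)=\lambda$ for some $\varepsilon\in(0,1]$.

The ideal $(f_1,\dots,f_s)$ is good, with $\varepsilon=1$. Since $S$ is Noetherian, it lies in an ideal $P$ that is maximal among good ideals. Fix $\varepsilon$ with $\lambda(P,\varepsilon)=\lambda$.

**Step 1: $P\neq\mathfrak m$.** By Lemma 1, $\lambda(\mathfrak m,\varepsilon)\le\lambda-\varepsilon<\lambda$.

**Step 2: $P$ is prime.** Let $g,h$ be forms of positive degree with $gh\in P$. If $u\in J_m(P,\varepsilon m)$, then $\operatorname{ord}g(u)+\operatorname{ord}h(u)\ge\varepsilon m$, so one of the two orders is at least $\varepsilon m/2$. Hence
$$J_m(P,\varepsilon m)\subset J_m\bigl(P+(g),\varepsilon m/2\bigr)\cup J_m\bigl(P+(h),\varepsilon m/2\bigr).$$
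Take dimensions, divide by $m$, and take the supremum over $m$. This gives
$$\lambda\le\max\bigl\{\lambda(P+(g),\varepsilon/2),\ \lambda(P+(h),\varepsilon/2)\bigr\}.$$
So $P+(g)$ or $P+(h)$ is good. By maximality, $g\in P$ or $h\in P$.

**Step 3: $P$ is $G$-stable.** Let $\sigma\in G$ act on $S$ and on $V_m$ through the coefficients. On $V_m$ it is a homeomorphism for the Zariski topology. It fixes each $f_i$, so it maps $J_m(P,\varepsilon m)$ onto $J_m(\sigma P,\varepsilon m)$. These two cones therefore have the same dimension, and Lemma 2 gives
$$
\frac{\dim J_{2m}\bigl(P+\sigma P,\ \tfrac{\varepsilon}{2}\cdot 2m\bigr)}{2m}\ \ge\ \frac{\dim J_m(P,\varepsilon m)}{m}.
$$
Taking the supremum over $m$ yields $\lambda(P+\sigma P,\varepsilon/2)\ge\lambda$. So $P+\sigma P$ is good, and maximality gives $\sigma P\subset P$. The same holds for $\sigma^{-1}$, so $\sigma P=P$.

**Step 4: descent to $k$.** Let $\mathfrak p=P\cap k[x_0,\dots,x_n]$. This is a homogeneous prime containing the $f_i$, so it defines a closed subscheme $Y\subset X$. By Step 3 and fact (C), applied in each degree, $P$ is generated by forms with coefficients in $k'$.

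If $k$ is perfect, then $k'=k$, and so $\mathfrak pS=P$. Otherwise $k$ has characteristic $p>0$, and each of these generators has a $p^r$-th power in $\mathfrak p$ for some $r$. Then $\sqrt{\mathfrak pS}=P$.

In both cases the underlying space of $Y_K$ is the zero set of $P$ in $\mathbb P^n_K$. By Steps 1 and 2, this set is nonempty and irreducible. So $Y$ is a geometrically irreducible $k$-subvariety of $X$. If $k$ is perfect, then $Y_K=\operatorname{Proj}(S/P)$ is integral. $\blacksquare$

## 5. Two remarks

**An example.** Take $k=\mathbb R$, $n=2$ and $f=x_0^2+x_1^2$. Over $\mathbb C$ we have $f=yz$, where $y=x_0+ix_1$ and $z=x_0-ix_1$. The cone $J_m$ is the union of the linear spaces
$$\{u:\ \operatorname{ord}y(u)\ge j,\ \operatorname{ord}z(u)\ge m-j\},\qquad 0\le j\le m.$$
Each has dimension $2m$, so $\lambda=2$. The conjugate ideals $(y)$ and $(z)$ are good with $\varepsilon=1$, and their sum is good with $\varepsilon=1/2$. This sum is a maximal good ideal, and $Y$ is the real point $(0:0:1)$.

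**Perfectness is needed in the Corollary.** Let $k$ be a separable closure of the rational function field $\mathbb F_p(a,b)$. It is PAC, and $[k:k^p]=p^2\ge p+1$. Choose $c_0,\dots,c_p\in k$ linearly independent over $k^p$. Then $\sum c_ix_i^p$ is a form of degree $p$ in $p+1$ variables with no nontrivial zero.
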